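\documentclass[reqno,12pt]{amsart}
\usepackage{amssymb,enumerate}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{ques}[thm]{Question}
\numberwithin{equation}{section}

\newcommand\Cpx{{\mathbf C}}
\newcommand\Reals{{\mathbf R}}
\newcommand\Tr{\operatorname{Tr}}
\newcommand\Ec{{\mathcal E}}
\newcommand\Pc{{\mathcal P}}

\begin{document}

\title[The BMV problem in many variables]{The Bessis--Moussa--Villani problem in many variables: inverse powers of hyperbolic polynomials}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The Bessis--Moussa--Villani (BMV) conjecture, proved by Stahl, is equivalent to the assertion that
$\det(1-x_1A_1-x_2A_2)^{-\alpha}$ has nonnegative Taylor coefficients for all positive semidefinite matrices $A_1,A_2$ and all $\alpha>0$.
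For three matrices this is false.
We show that it is true for $d$ matrices, of any size, whenever $\alpha\ge1000d$.
More generally, if $p$ is a hyperbolic or real zero polynomial of any degree in $d$ variables and $\alpha\ge1000d$, then $p^{-\alpha}$ is the Laplace transform of a positive measure, and this measure is log--concave.

The linear growth in $d$ is optimal.
For general $p$ the measure need not exist when $\alpha<(d-2)/2$, and even for determinants it need not be log--concave when $\alpha<(d+1)/2$.
This determines, up to a constant factor, the threshold in the complete monotonicity problem of Scott and Sokal and of Micha{\l}ek, Sturmfels, Uhler and Zwiernik.
\end{abstract}

\keywords{BMV conjecture, hyperbolic polynomials, complete monotonicity, log--concavity}


\maketitle

\section{Introduction}

In 1975, Bessis, Moussa and Villani~\cite{BMV} conjectured that $t\mapsto\Tr e^{A-tB}$ is the Laplace transform of a positive measure on $[0,\infty)$ whenever $A$ is a Hermitian matrix and $B$ is positive semidefinite.
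Lieb and Seiringer~\cite{LS} found an equivalent algebraic statement: for positive semidefinite $A$ and $B$, the sum $S_{m,k}(A,B)$ of all words of length $m$ with $k$ letters $B$ has nonnegative trace.
Sums of Hermitian squares establish this in low degrees~\cite{KS}, but Collins, Dykema and Torres--Ayala~\cite{CDT} showed that they cannot do so in general.
The conjecture was proved by Stahl~\cite{St}.
Hein\"avaara's tracial joint spectral measure~\cite{He} gave a second proof, and also answers the question about Hermitian letters raised in~\cite{CDT}.
P\u aunescu, R\u adulescu and Thom~\cite{PRT} have extended the result to finite von Neumann algebras.

All of this concerns two letters, and our subject is what remains true for more.
Let $A_1,\ldots,A_d$ be matrices and write $x\cdot A=x_1A_1+\cdots+x_dA_d$.
For a multi--index $\kappa$, let $S_\kappa$ be the sum of all words having $\kappa_j$ letters equal to $A_j$.
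Define $P_\kappa(\alpha)$ by
\begin{equation}\label{eq:gen}
\det(1-x\cdot A)^{-\alpha}
=\exp\bigg(\alpha\sum_{\kappa\ne0}\frac{\Tr S_\kappa}{|\kappa|}\,x^\kappa\bigg)
=\sum_\kappa P_\kappa(\alpha)\,x^\kappa .
\end{equation}
For $\kappa\neq0$ we have $P_\kappa(\alpha)=\alpha\Tr S_\kappa/|\kappa|+O(\alpha^2)$.
Hence the traces $\Tr S_\kappa$ are all nonnegative if and only if $P_\kappa(\alpha)\ge0$ for all $\kappa$ and all $\alpha>0$.
For two positive semidefinite letters, this is Stahl's theorem.
For three it fails.
If $A_1,A_2,A_3$ are the projections onto three lines in $\Reals^2$ at equal angles, then
\[
P_{(1,1,1)}(\alpha)=\alpha(\alpha+1)(\alpha-\tfrac14).
\]
So a theorem for $d$ letters must restrict $\alpha$.
One would like the restriction to depend only on $d$, and not on $\kappa$ or on the size of the matrices.

The natural setting for this problem is wider than that of determinants.
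A polynomial $p\in\Reals[x_1,\ldots,x_d]$ with $p(0)=1$ is a {\em real zero polynomial} if $t\mapsto p(tx)$ has only real zeros for every $x\in\Reals^d$.
We put
\[
\Omega_p=\{x\in\Reals^d\mid p(tx)>0\text{ for all }t\in[0,1]\}.
\]
One example is $\det(1+x\cdot A)$ with $A_j$ Hermitian.
Another is $h(e+x)/h(e)$, where $h$ is a homogeneous polynomial that is hyperbolic in the direction $e$; in this case $e+\Omega_p$ is the hyperbolicity cone of $h$.

\begin{ques}\label{ques:main}
For which $\alpha>0$ is $p^{-\alpha}$ the Laplace transform of a positive measure, for every real zero polynomial $p$ in $d$ variables?
\end{ques}

For hyperbolic polynomials, this is the question of when $h^{-\alpha}$ is completely monotone.
It was studied by Scott and Sokal~\cite{SS}.
Micha{\l}ek, Sturmfels, Uhler and Zwiernik~\cite{MSUZ} conjectured that every hyperbolic polynomial has at least one such exponent.
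The measure is known to exist
\begin{enumerate}[$\bullet$]
\item for $d\le2$ and every $\alpha>0$, because every such $p$ is a determinant~\cite{HV} and Hein\"avaara's measure provides a L\'evy--Khintchine formula for $-\log p$;
\item for determinants of $n\times n$ Hermitian matrices, if $\alpha$ is an integer or $\alpha>n-1$, by way of the Wishart distributions (see~\cite{Gi},~\cite{SS});
\item for elementary symmetric polynomials and sufficiently large $\alpha$, by work of Kozhasov, Micha{\l}ek and Sturmfels~\cite{KMS}.
\end{enumerate}
The closest earlier work that we know of is a recent preprint of Wei~\cite{W}, which we cite from memory and do not use.
As we recall it, it proves the conjecture of~\cite{MSUZ} for $\alpha\ge4096d^2$ by a Gaussian approximation.
We therefore claim no priority for the existence of an admissible exponent.
Our main result gives the correct order of the threshold, and shows that the measure is log--concave.

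\begin{thm}\label{thm:main}
Let $p$ be a real zero polynomial in $d$ variables and let $\alpha$ be a real number, $\alpha\ge1000d$.
Then there is a log--concave probability measure $\mu$ on $\Reals^d$ such that
\begin{equation}\label{eq:main}
p(x)^{-\alpha}=\int e^{-\langle x,y\rangle}\,d\mu(y),\qquad(x\in\Omega_p).
\end{equation}
\end{thm}

Both conclusions require $\alpha$ to grow linearly with $d$.
In Section~\ref{sec:neg} we give a quadratic $p$ for which no positive measure exists when $0<\alpha<(d-2)/2$.
We also give a determinant of real symmetric matrices for which the measure exists but is not log--concave when $0<\alpha<(d+1)/2$.
Two--sided bounds for the density of $\mu$, and for the Hessian of its logarithm, are in Proposition~\ref{prop:density}.

\begin{cor}\label{cor:hyp}
Let $h$ be a homogeneous polynomial in $d$ variables, hyperbolic in the direction $e$, with $h(e)>0$.
If $\alpha\ge1000d$, then on the hyperbolicity cone $h^{-\alpha}$ is the Laplace transform of a log--concave measure supported in the dual cone.
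In particular, $h^{-\alpha}$ is completely monotone on the hyperbolicity cone.
\end{cor}

For matrices we obtain many--variable versions of both forms of the BMV conjecture.
If $H$ is Hermitian with eigenvalues $\lambda_1,\ldots,\lambda_n$, let $\Ec_\alpha(H)$ be the expectation of $\exp(\sum_iw_i\lambda_i)$, where $w$ has the Dirichlet distribution with parameters $(\alpha,\ldots,\alpha)$.
Then $\Ec_\alpha(H)\to\frac1n\Tr e^H$ as $\alpha\to0$, so $\Ec_\alpha$ deforms the trace of the exponential in the same way that $P_\kappa(\alpha)$ deforms $\Tr S_\kappa$.

\begin{thm}\label{thm:matrix}
Let $A_0,A_1,\ldots,A_d$ be Hermitian $n\times n$ matrices, with $n$ arbitrary.
\begin{enumerate}[(i)]
\item If $A_1,\ldots,A_d$ are positive semidefinite and $\alpha\ge1000d$, then $P_\kappa(\alpha)\ge0$ for all $\kappa$.
\item If $\alpha\ge1000(d+1)$, then $x\mapsto\Ec_\alpha(A_0-x\cdot A)$ is the Laplace transform of a log--concave measure on $\Reals^d$.
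This measure is supported in $[0,\infty)^d$ if $A_1,\ldots,A_d$ are positive semidefinite.
\item If $A_1,\ldots,A_d$ are real and $g_1,\ldots,g_N$ are independent standard Gaussian vectors in $\Reals^n$, with $N\ge2000d$, then the random vector $\big(\sum_{l=1}^N\langle A_jg_l,g_l\rangle\big)_{1\le j\le d}$ has a log--concave distribution.
\end{enumerate}
\end{thm}

Part~(iii) can fail for every $N\le d$.
We have not found the best constant in Theorem~\ref{thm:main}.
Nor do we know whether, for determinants, the mere existence of the measure sets in earlier than order $d$; see Question~\ref{ques:open}.

\medskip
The proof starts by writing the density of $\mu$ as a Fourier integral through a saddle point.
When $\alpha$ is only a constant multiple of $d$, the phase of the integrand need not be small, and we make no attempt to control it.
Instead, we solve a Poisson equation for the complex weight, up to a remainder of degree $6d+1$.
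This shows that the integral satisfies a linear differential equation in $\alpha$ with a very small forcing term, which prevents it from vanishing.
The same Poisson equation then gives log--concavity.
The idea of computing averages from such an equation is that of Stein's method~\cite{Ste}; for complex weights it underlies the complex Langevin method of physics~\cite{Pa},~\cite{ASS}.
No results from these theories are needed.

\section{Some estimates for real zero polynomials}
\label{sec:est}

We write $|z|$ for the Hermitian norm on $\Cpx^d$ and $z\cdot w=\sum_jz_jw_j$ for the bilinear product.
For a homogeneous polynomial $P$ with complex coefficients, let
\[
\|P\|=\max\{|P(z)|\mid z\in\Cpx^d,\ |z|=1\}.
\]
We will use three published results.
\begin{enumerate}[$\bullet$]
\item (G\aa rding~\cite{Ga}; see also~\cite{HV}.) If $p$ is a real zero polynomial, then $\Omega_p$ is open and convex, $p$ vanishes on its boundary, and $p(a+x)/p(a)$ is a real zero polynomial in $x$ for every $a\in\Omega_p$.
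\item (Helton and Vinnikov~\cite{HV}.) Every real zero polynomial in two variables has the form $\det(1+sA+tB)$, with $A$ and $B$ real symmetric.
\item (Banach~\cite{Ba}.) The symmetric $m$--linear form associated with a homogeneous polynomial $P$ of degree $m$ on $\Cpx^d$ has norm $\|P\|$.
\end{enumerate}

\begin{lemma}\label{lem:poly}
Let $P$ be homogeneous of degree $m$ on $\Cpx^d$. Then
\[
|\nabla P(z)|\le m\|P\|\,|z|^{m-1},\qquad\|\Delta P\|\le m(4d+2m)\|P\|.
\]
\end{lemma}
\begin{proof}
The first inequality follows from Banach's theorem, which also gives $|\partial_u^2P(z)|\le m^2\|P\|$ for unit vectors $u$ and $z$.
Fix a unit vector $z$.
Choose a real orthonormal basis $e_1,\ldots,e_d$ such that the real and imaginary parts of $z$ are orthogonal to $e_j$ for all $j\ge3$.
The Laplacian can be computed in this basis.
For $j\ge3$ and $t\in\Cpx$ we have $|z+te_j|^2=1+|t|^2$, so Cauchy's estimate on the circle $|t|=m^{-1/2}$ gives
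\[
|\partial_{e_j}^2P(z)|\le2m(1+1/m)^{m/2}\|P\|\le4m\|P\|.
\]
The remaining directions contribute at most $2m^2\|P\|$.
\end{proof}

Let $p$ be a real zero polynomial.
For $x\in\Reals^d$, write $p(tx)=\prod_j(1+t\lambda_j(x))$ with $\lambda_j(x)$ real.
Then $\sum_j\lambda_j(x)^2=-\partial_x^2\log p(0)$ is a quadratic form in $x$.
We call $p$ {\em normalized} if this form equals $|x|^2$.

In the rest of this section and in the next, $p$ is normalized.
For $\xi\in\Reals^d$ put
\[
\Phi(\xi)=i\,\xi\cdot\nabla p(0)-\log p(i\xi)=\sum_j\big(i\lambda_j(\xi)-\log(1+i\lambda_j(\xi))\big),
\]
with principal logarithms in the sum.
This function is smooth, and $\Phi(-\xi)=\overline{\Phi(\xi)}$.
The homogeneous terms of its Taylor series at $0$ are the polynomials
\[
\Phi_m(\xi)=\frac{(-i)^m}m\sum_j\lambda_j(\xi)^m,\qquad(m\ge2).
\]
In particular, $\Phi_2(\xi)=-\frac12\,\xi\cdot\xi$.
Let $\Phi^{(r)}=\Phi-\sum_{2\le m\le r}\Phi_m$, so that $\Phi^{(1)}=\Phi$.

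\begin{lemma}\label{lem:Phi}
For $m\ge2$, $r\ge1$, $\xi\in\Reals^d$ and real unit vectors $u$, we have
\begin{enumerate}[(i)]
\item $\|\Phi_m\|\le1/m$,
\item $|\partial_u\Phi^{(r)}(\xi)|\le|\xi|^r$,
\item $|e^{\Phi(\xi)}|\le(1+|\xi|^2)^{-1/2}$.
\end{enumerate}
\end{lemma}
\begin{proof}
Given $x,y\in\Reals^d$, the Helton--Vinnikov theorem yields real symmetric $A$ and $B$ with $p(sx+ty)=\det(1+sA+tB)$.
Since $p$ is normalized, their Hilbert--Schmidt norms are $\|A\|_2=|x|$ and $\|B\|_2=|y|$.
The identity
\[
m\,\Phi_m(sx+ty)=(-i)^m\Tr(sA+tB)^m
\]
holds for real $s$ and $t$, hence also for complex ones.
Thus
\[
m\,|\Phi_m(x+iy)|\le\|A+iB\|_2^m=(|x|^2+|y|^2)^{m/2},
\]
which is~(i).

Taking $x=\xi$ and $y=u$, we find
\[
\partial_u\Phi(\xi)=-\Tr\big(BA(1+iA)^{-1}\big),\qquad\partial_u\Phi_m(\xi)=(-i)^m\Tr(BA^{m-1}).
\]
Summing the finite geometric series gives
\[
\partial_u\Phi^{(r)}(\xi)=(-i)^{r+1}\Tr\big(BA^r(1+iA)^{-1}\big).
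\]
This has modulus at most $\|B\|_2\|A^r\|_2\le|\xi|^r$, proving~(ii).
Finally, (iii) follows from $\prod_j(1+\lambda_j(\xi)^2)\ge1+|\xi|^2$.
\end{proof}

From now on $\alpha\ge1000d$, and we put
\begin{equation}\label{eq:param}
M=6d,\qquad\rho=\rho(\alpha)=10\sqrt{d/\alpha}.
\end{equation}
Thus $\alpha\rho^2=100d$, $\rho^2\le1/10$ and $\rho<1/3$.
Let
\[
J_k=\Big(\frac\alpha{2\pi}\Big)^{d/2}\int_{\Reals^d}|\xi|^k(1+|\xi|^2)^{-\alpha/2}\,d\xi .
\]

\begin{lemma}\label{lem:J}
We have $J_0\le e^d$ and
\[
J_{M+1}\le0.3\,e^{-7d}\rho^{M+1},\qquad J_{M+2}\le0.09\,e^{-7d}\rho^{M+2}.
\]
\end{lemma}
\begin{proof}
Let $0\le k\le M+2$ and $t=(k+d)/2$, so that $2t\le9d$ and $2t+2\le11d$.
Polar coordinates give
\[
J_k=\Big(\frac\alpha2\Big)^{d/2}\,\frac{\Gamma(t)}{\Gamma(d/2)}\,\frac{\Gamma(\alpha/2-t)}{\Gamma(\alpha/2)}.
\]
We have $\Gamma'(s)/\Gamma(s)\le\log s$ for $s>0$, and $\Gamma'(s)/\Gamma(s)\ge\log(s-1)$ for $s>1$.
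So the two quotients are at most $t^{k/2}$ and $(\alpha/2-t-1)^{-t}$, respectively.
Therefore
\[
J_k\le\Big(\frac{2t}\alpha\Big)^{k/2}\Big(1-\frac{2t+2}\alpha\Big)^{-t}
\le(0.3\rho)^k\,(0.989)^{-9d/2}\le(0.3\rho)^ke^{d/20}.
\]
It remains to note that $(0.3)^6e^{1/20}<e^{-7}$.
\end{proof}

\section{An oscillatory integral}
\label{sec:osc}

In this section, we study the complex averages
\[
I_\alpha(F)=\Big(\frac\alpha{2\pi}\Big)^{d/2}\int_{\Reals^d}F(\xi)\,e^{\alpha\Phi(\xi)}\,d\xi,
\qquad Z(\alpha)=I_\alpha(1).
\]
Note that $Z(\alpha)$ is real, and that $|I_\alpha(F)|\le J_k$ whenever $|F(\xi)|\le|\xi|^k$.
Consider the operator
\[
LG=\alpha^{-1}\Delta G+\nabla\Phi\cdot\nabla G
=\alpha^{-1}e^{-\alpha\Phi}\operatorname{div}\big(e^{\alpha\Phi}\nabla G\big).
\]
If $G$ is a polynomial of degree at most $M$ and $H$ is affine, then integration by parts gives
\begin{equation}\label{eq:parts}
I_\alpha(H\,LG)=-\alpha^{-1}I_\alpha(\nabla H\cdot\nabla G),
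\quad\text{and in particular}\quad I_\alpha(LG)=0.
\end{equation}
By Lemma~\ref{lem:Phi}, all these integrals converge absolutely and there are no terms at infinity.

Let $\Pc$ be the space of polynomials $U=U_1+\cdots+U_M$, where $U_j$ is homogeneous of degree $j$, with the norm
\[
\|U\|_\rho=\sum_{j=1}^M\rho^j\|U_j\|.
\]
The next lemma solves the equation $F+LG=\text{constant}$ up to order $M$.

\begin{lemma}\label{lem:poisson}
Let $F$ be a continuous function on $\Reals^d$.
Suppose $V\in\Pc$ and $b\ge0$ satisfy $|F(\xi)-F(0)-V(\xi)|\le b|\xi|^{M+1}$ for all $\xi\in\Reals^d$.
Then there are $U\in\Pc$, $c\in\Cpx$ and a function $R$ such that, with $G=\sum_jU_j/j$,
\begin{equation}\label{eq:poisson}
F+LG=c+R
\end{equation}
and
\begin{align}
\|U\|_\rho&\le3\|V\|_\rho,\label{eq:U}\\
|c-F(0)|&\le0.03\|V\|_\rho,\label{eq:c}\\
|R(\xi)|&\le\big(b+5\rho^{-M}\|V\|_\rho\big)|\xi|^{M+1},\qquad(\xi\in\Reals^d),\label{eq:R}\\
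U_1&=V_1+\Delta U_3/(3\alpha).\label{eq:U1}
\end{align}
In particular, $I_\alpha(F)=cZ(\alpha)+I_\alpha(R)$.
\end{lemma}
\begin{proof}
Define a linear map $T:\Pc\to\Pc$ by
\[
TU=\frac1\alpha\sum_{j=3}^M\frac{\Delta U_j}j+\sum_{j=1}^M\ \sum_{m=3}^{M-j+2}\frac{\nabla\Phi_m\cdot\nabla U_j}j .
\]
By Lemma~\ref{lem:poly}, the norm of the first sum is at most
\[
\frac{4d+2M}{\alpha\rho^2}\|U\|_\rho=0.16\|U\|_\rho .
\]
The term $\nabla\Phi_m\cdot\nabla U_j/j$ is homogeneous of degree $m+j-2$, and by Lemmas~\ref{lem:poly} and~\ref{lem:Phi}(i) we have $\|\nabla\Phi_m\cdot\nabla U_j/j\|\le\|U_j\|$.
So the norm of the double sum is at most $\sum_{m\ge3}\rho^{m-2}\|U\|_\rho\le\frac12\|U\|_\rho$.
Thus $T$ has norm at most $2/3$, and the equation $U=V+TU$ has a solution satisfying~\eqref{eq:U}.
The double sum has no terms of degree one, which gives~\eqref{eq:U1}.

By Euler's identity, $\nabla\Phi_2\cdot\nabla G=-U$. Hence
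\[
LG=\frac{\Delta U_2}{2\alpha}-U+TU+\sum_{j=1}^M\frac{\nabla\Phi^{(M-j+2)}\cdot\nabla U_j}j .
\]
Since $-U+TU=-V$, we obtain~\eqref{eq:poisson} with
\[
c=F(0)+\frac{\Delta U_2}{2\alpha},\qquad
R=F-F(0)-V+\sum_{j=1}^M\frac{\nabla\Phi^{(M-j+2)}\cdot\nabla U_j}j .
\]
The constant $\frac12\Delta U_2$ is the sum of the values of $U_2$ at the standard basis vectors.
So $|c-F(0)|\le d\alpha^{-1}\rho^{-2}\|U\|_\rho=\|U\|_\rho/100$, which gives~\eqref{eq:c}.

Splitting $w\in\Cpx^d$ into real and imaginary parts, we get from Lemma~\ref{lem:Phi}(ii) that
$|\nabla\Phi^{(r)}(\xi)\cdot w|\le\sqrt2\,|\xi|^r|w|$.
So the $j$th term of the sum in $R$ has modulus at most $\sqrt2\,\|U_j\|\,|\xi|^{M+1}$.
Now $\sum_j\|U_j\|\le\rho^{-M}\|U\|_\rho$ and $3\sqrt2<5$, and~\eqref{eq:R} follows.
The last assertion is a consequence of~\eqref{eq:parts}.
\end{proof}

\begin{prop}\label{prop:Z}
For all $\alpha\ge1000d$, we have $Z(\alpha)\ge0.95\,e^{-3d/2}$.
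\end{prop}
\begin{proof}
We first note that $Z(\alpha)\to1$ as $\alpha\to\infty$.
Indeed, after substituting $\xi=u/\sqrt\alpha$, the integrand tends pointwise to $e^{-|u|^2/2}$.
By Lemma~\ref{lem:Phi}(iii) it is dominated by
\[
(1+|u|^2/\alpha)^{-\alpha/2}\le(1+|u|^2/(d+1))^{-(d+1)/2},
\]
which is integrable.

Differentiating under the integral sign gives $Z'=\frac d{2\alpha}Z+I_\alpha(\Phi)$.
Integrating the divergence of $\xi e^{\alpha\Phi}$ gives $d\,Z+\alpha I_\alpha(\xi\cdot\nabla\Phi)=0$.
Therefore
\[
Z'(\alpha)=I_\alpha(F),\qquad F=\Phi-\tfrac12\,\xi\cdot\nabla\Phi .
\]
The quadratic term of $F$ cancels, and its Taylor polynomial of degree $M$ is
$V=\sum_{m=3}^M(1-\frac m2)\Phi_m$.
By Lemma~\ref{lem:Phi}(i),
\[
\|V\|_\rho\le\frac{\rho^3}{2(1-\rho)}\le\frac34\rho^3 .
\]
Moreover, $F-V=\Phi^{(M)}-\frac12\xi\cdot\nabla\Phi^{(M)}$.
By Lemma~\ref{lem:Phi}(ii), integrated along rays for the first term, this has modulus at most $(\frac1{M+1}+\frac12)|\xi|^{M+1}$.
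So Lemma~\ref{lem:poisson} applies with $b=1$.
It yields $|c|\le0.0225\rho^3$ and, since $\rho^{M-3}\le\frac14$, also $|R(\xi)|\le4\rho^{3-M}|\xi|^{M+1}$.
Using Lemma~\ref{lem:J}, we conclude
\begin{equation}\label{eq:ode}
|Z'(\alpha)|\le0.0225\,\rho^3\,|Z(\alpha)|+1.2\,e^{-7d}\rho^4 .
\end{equation}

Both coefficients in~\eqref{eq:ode} are integrable at infinity.
In fact, by~\eqref{eq:param},
\begin{gather*}
\Lambda(\alpha):=\int_\alpha^\infty0.0225\,\rho(t)^3\,dt=4.5\,d\rho\le\tfrac32d,\\
\int_\alpha^\infty1.2\,\rho(t)^4\,dt=120\,d\rho^2\le12d .
\end{gather*}
Let $\alpha_0\ge1000d$ be the least number such that $Z>0$ on $(\alpha_0,\infty)$.
On this interval, \eqref{eq:ode} gives $(Ze^\Lambda)'\le1.2\,e^{-11d/2}\rho^4$.
Integrating from $\alpha$ to $\infty$, we get
\[
1-Z(\alpha)e^{\Lambda(\alpha)}\le12d\,e^{-11d/2}\le12e^{-11/2}<0.05 .
\]
Thus $Z\ge0.95\,e^{-3d/2}$ on $(\alpha_0,\infty)$, and by continuity also at $\alpha_0$.
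The minimality of $\alpha_0$ now forces $\alpha_0=1000d$.
\end{proof}

We may therefore define the normalized averages $E(F)=I_\alpha(F)/Z(\alpha)$.

\begin{prop}\label{prop:var}
Let $\alpha\ge1000d$, let $v$ be a real unit vector and let $\ell(\xi)=v\cdot\xi$. Then
\[
\big|\alpha\big(E(\ell^2)-E(\ell)^2\big)-1\big|\le\tfrac12 .
\]
\end{prop}
\begin{proof}
Put $\delta=e^{-7d}/Z(\alpha)$.
By Proposition~\ref{prop:Z}, we have $d\delta\le de^{-11d/2}/0.95\le1/200$.

Apply Lemma~\ref{lem:poisson} with $F=V=\ell$ and $b=0$.
Since $\|\ell\|_\rho=\rho$, we obtain $\ell-c=R-LG$, where
\[
\|U\|_\rho\le3\rho,\qquad|c|\le0.03\rho,\qquad|R(\xi)|\le5\rho^{1-M}|\xi|^{M+1}.
\]
Let $H=\partial_vG$.
By~\eqref{eq:parts}, we have $E(\ell-c)=E(R)$ and
\[
E\big((\ell-c)^2\big)=E\big((\ell-c)R\big)+\alpha^{-1}E(H).
\]
Consequently,
\begin{equation}\label{eq:var}
\alpha\big(E(\ell^2)-E(\ell)^2\big)=E(H)+\alpha E\big((\ell-c)R\big)-\alpha E(R)^2 .
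\end{equation}
Lemma~\ref{lem:J} bounds the last two terms:
\begin{align}
\alpha\,|E((\ell-c)R)|&\le5\,(0.09+0.009)\,\alpha\rho^3\delta\le50\rho\,d\delta\le0.08,\label{eq:v1}\\
\alpha\,|E(R)|^2&\le\alpha\,(1.5\rho^2\delta)^2=225\rho^2d\delta^2\le0.001.\label{eq:v2}
\end{align}

It remains to estimate $E(H)$.
The polynomial $H-H(0)$ belongs to $\Pc$, and by Lemma~\ref{lem:poly} its norm is at most $\rho^{-1}\|U\|_\rho\le3$.
Applying Lemma~\ref{lem:poisson} a second time, now to $F=H$ with $b=0$, and using Lemma~\ref{lem:J}, we get
\begin{equation}\label{eq:v3}
|E(H)-H(0)|\le0.09+4.5\rho\delta\le0.1 .
\end{equation}
Finally, $H(0)=U_1(v)$ and $\|U_3\|\le3\rho^{-2}$.
So~\eqref{eq:U1} and Lemma~\ref{lem:poly} give
\begin{equation}\label{eq:v4}
|H(0)-1|\le\frac{(4d+6)\|U_3\|}\alpha\le\frac{30d}{\alpha\rho^2}=0.3 .
\end{equation}
The bounds~\eqref{eq:v1}--\eqref{eq:v4} add up to less than $\frac12$, and the result follows from~\eqref{eq:var}.
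\end{proof}

\section{Proof of Theorem~\ref{thm:main}}
\label{sec:proof}

In this section, $p$ is an arbitrary real zero polynomial and $\alpha\ge1000d$.
For $a\in\Omega_p$, let $Q_a$ be the Hessian matrix of $-\log p$ at $a$.
By G\aa rding's theorem, for $\xi\in\Reals^d$ we can write $p(a+t\xi)=p(a)\prod_j(1+t\lambda_j)$ with $\lambda_j$ real, and then $\sum_j\lambda_j^2=\langle Q_a\xi,\xi\rangle$.
It follows that
\begin{equation}\label{eq:decay}
|p(a+i\xi)|\ge p(a)\big(1+\langle Q_a\xi,\xi\rangle\big)^{1/2}.
\end{equation}
Thus $p$ has no zeros in the convex tube $\Omega_p+i\Reals^d$, and $p^{-\alpha}$ has a holomorphic branch there that is positive on $\Omega_p$.
Also, $Q_a$ is positive definite unless $p$ is constant on a line through $a$.

\begin{prop}\label{prop:density}
Suppose $\Omega_p$ contains no line.
Then there is a real function $q$ of class $C^2$ on $\Reals^d$ such that
\begin{equation}\label{eq:laplace}
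p(x)^{-\alpha}=\int e^{-\langle x,y\rangle}q(y)\,dy,\qquad(x\in\Omega_p).
\end{equation}
If $y=\alpha\nabla\log p(a)$ with $a\in\Omega_p$, then
\begin{gather}
e^{-2d}\le\frac{q(y)}{e^{\langle a,y\rangle}\,p(a)^{-\alpha}\det(2\pi\alpha Q_a)^{-1/2}}\le e^d,\label{eq:qbound}\\
\tfrac12(\alpha Q_a)^{-1}\le-\nabla^2\log q(y)\le\tfrac32(\alpha Q_a)^{-1}.\label{eq:hess}
\end{gather}
\end{prop}
\begin{proof}
By hypothesis, every $Q_a$ is positive definite.
So~\eqref{eq:decay} shows that $|p(a+i\xi)^{-\alpha}|=O((1+|\xi|)^{-\alpha})$, locally uniformly in $a$.
By Cauchy's theorem, the function
\begin{equation}\label{eq:q}
q(y)=(2\pi)^{-d}\int_{\Reals^d}e^{(a+i\xi)\cdot y}\,p(a+i\xi)^{-\alpha}\,d\xi
\end{equation}
does not depend on $a\in\Omega_p$.
It is real and of class $C^2$.
The function $e^{-\langle a,y\rangle}q(y)$ is bounded for each $a$ in the open set $\Omega_p$, so for each such $a$ it decays exponentially.
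Fourier inversion gives~\eqref{eq:laplace}.

Now let $y=\alpha\nabla\log p(a)$.
The polynomial $x\mapsto p(a+Q_a^{-1/2}x)/p(a)$ is a normalized real zero polynomial.
Let $I_\alpha$, $Z$ and $E$ be the objects attached to it in Section~\ref{sec:osc}.
Replacing $\xi$ by $Q_a^{-1/2}\xi$ in~\eqref{eq:q}, we find for $w\in\Reals^d$ that
\[
q(y+w)=e^{\langle a,y+w\rangle}\,p(a)^{-\alpha}\det(2\pi\alpha Q_a)^{-1/2}\;
I_\alpha\big(e^{i\,\xi\cdot Q_a^{-1/2}w}\big).
\]
For $w=0$, the last factor is $Z(\alpha)$.
So~\eqref{eq:qbound} follows from Proposition~\ref{prop:Z} and from $Z(\alpha)\le J_0\le e^d$.
Taking $w=tQ_a^{1/2}v$ for a real unit vector $v$, we get
\[
-\frac{d^2}{dt^2}\bigg|_{t=0}\log q(y+tQ_a^{1/2}v)=E(\ell^2)-E(\ell)^2,
\]
where $\ell(\xi)=v\cdot\xi$.
By Proposition~\ref{prop:var}, this real number lies between $1/(2\alpha)$ and $3/(2\alpha)$.
This is~\eqref{eq:hess}.
\end{proof}

We will use two standard facts about measures.
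First, log--concavity of finite measures is preserved by restriction to convex sets, by linear images and by weak limits~\cite{Bo}.
Second, suppose the Laplace transforms of a sequence of finite positive measures converge to a finite limit at each point of an open convex set containing $0$.
Then the measures converge weakly, and on that set the Laplace transform of their limit is the limit of the transforms.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Suppose first that $\Omega_p$ is bounded, and let $y\in\Reals^d$.
The function $a\mapsto\langle a,y\rangle-\alpha\log p(a)$ tends to $+\infty$ at the boundary of $\Omega_p$, so it has a minimum point $a\in\Omega_p$.
There $y=\alpha\nabla\log p(a)$.
Thus~\eqref{eq:qbound} and~\eqref{eq:hess} apply at every $y$, and $q$ is positive and log--concave on $\Reals^d$.
By~\eqref{eq:laplace}, the measure $q(y)\,dy$ has the required properties.

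In general, for $\varepsilon>0$ let
\[
p_\varepsilon(x)=p(x)\prod_{j=1}^d(1-\varepsilon^2x_j^2).
\]
This is a real zero polynomial in the same $d$ variables, and $\Omega_{p_\varepsilon}$ is the intersection of $\Omega_p$ with the cube $(-1/\varepsilon,1/\varepsilon)^d$.
By the first case, $p_\varepsilon^{-\alpha}$ is the Laplace transform on $\Omega_{p_\varepsilon}$ of a log--concave probability measure $\mu_\varepsilon$.
As $\varepsilon\to0$, these transforms converge to $p^{-\alpha}$ at every point of $\Omega_p$.
So $\mu_\varepsilon$ converges weakly to a log--concave probability measure $\mu$ satisfying~\eqref{eq:main}.
\end{proof}

\section{Consequences for hyperbolic polynomials and for matrices}
\label{sec:cons}

We will repeatedly use the following observation.
If the Laplace transform of a positive measure is bounded on the ray $\{tw\mid t\ge0\}$, then the measure is supported in the half--space $\{y\mid\langle w,y\rangle\ge0\}$.

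\begin{proof}[Proof of Corollary~\ref{cor:hyp}]
Let $\mu$ be the measure given by Theorem~\ref{thm:main} for $p(x)=h(e+x)/h(e)$.
On the hyperbolicity cone, $h^{-\alpha}$ is the Laplace transform of the log--concave measure $h(e)^{-\alpha}e^{\langle e,y\rangle}\,d\mu(y)$.
If $w$ lies in the cone, then the zeros of $t\mapsto p(tw)$ are negative, so $p(tw)\ge1$ for $t\ge0$.
Hence $\mu$ is supported in the dual cone.
Differentiation under the integral sign gives complete monotonicity.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:matrix}]
For~(i), let $\mu$ be the measure given by Theorem~\ref{thm:main} for $\det(1+x\cdot A)$.
Since $\det(1+tA_j)\ge1$ for $t\ge0$, it is supported in $[0,\infty)^d$.
Comparing~\eqref{eq:gen} and~\eqref{eq:main}, we get
\[
P_\kappa(\alpha)=\frac1{\kappa!}\int y^\kappa\,d\mu(y)\ge0 .
\]

For~(iii), the Laplace transform of the random vector in question is $\det(1+2x\cdot A)^{-N/2}$ near $x=0$.
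So its distribution is the measure of Theorem~\ref{thm:main}, with $\alpha=N/2$.

For~(ii), let $H$ be Hermitian with eigenvalues $\lambda_i$, and let $s>\max_i\lambda_i$.
Write each factor $(s-\lambda_i)^{-\alpha}$ as a gamma integral in a variable $u_i$, and substitute $u=tw$ with $\sum_iw_i=1$.
This gives
\begin{equation}\label{eq:dir}
\det(s-H)^{-\alpha}=\frac1{\Gamma(n\alpha)}\int_0^\infty e^{-st}\,t^{n\alpha-1}\,\Ec_\alpha(tH)\,dt .
\end{equation}
Put $H(x)=A_0-x\cdot A$ and fix $s_0>\|A_0\|$.
Then
\[
p(s,x)=\frac{\det(s_0+s-H(x))}{\det(s_0-A_0)}
\]
is a real zero polynomial in $d+1$ variables, and for each $x$ we have $(s,x)\in\Omega_p$ for all large $s$.
Let $\mu$ be the corresponding measure, in the variables $(t,y)\in\Reals\times\Reals^d$.
By~\eqref{eq:dir} and the uniqueness of Laplace transforms, the image of $e^{-\langle x,y\rangle}\,d\mu(t,y)$ under $(t,y)\mapsto t$ is
\[
\gamma\,e^{-s_0t}\,t^{n\alpha-1}\,\Ec_\alpha(tH(x))\,dt,\qquad(t>0),
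\]
where $\gamma>0$ does not depend on $x$.
The measures on $\Reals^d$ defined by $\nu_\varepsilon(K)=\varepsilon^{-1}\mu([1,1+\varepsilon]\times K)$ are log--concave.
As $\varepsilon\to0$, their Laplace transforms converge to $\gamma e^{-s_0}\Ec_\alpha(H(x))$ for every $x\in\Reals^d$.
A multiple of their weak limit is the required measure.
If the $A_j$ are positive semidefinite, then $\Ec_\alpha(H(x))\le e^{\|A_0\|}$ for $x\in[0,\infty)^d$, which gives the assertion about the support.
\end{proof}

\section{Some negative results}
\label{sec:neg}

In this section, we show that Theorem~\ref{thm:main} is sharp up to the value of the constant.
We write $x=(x_1,x')$ with $x'\in\Reals^{d-1}$.
The first example is classical (see~\cite{SS}), and we include the short proof.

\begin{prop}\label{prop:lorentz}
Let $p(x)=(1+x_1)^2-|x'|^2$.
This is a real zero polynomial, and if $0<\alpha<(d-2)/2$, then no positive measure satisfies~\eqref{eq:main}.
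\end{prop}
\begin{proof}
We have $p(tx)=(1+tx_1+t|x'|)(1+tx_1-t|x'|)$, so $p$ is a real zero polynomial.
Suppose $\mu$ satisfies~\eqref{eq:main}.
If $w_1\ge|w'|$, then $p(tw)\ge1$ for $t\ge0$.
Hence $\mu$ is supported in the cone $y_1\ge|y'|$.
Applying $\partial_1^2-\partial_2^2-\cdots-\partial_d^2$ to~\eqref{eq:main} at $x=0$, we get
\[
2\alpha(2\alpha+2-d)=\int(y_1^2-|y'|^2)\,d\mu(y)\ge0 .
\]
Thus $\alpha\ge(d-2)/2$.
\end{proof}

\begin{prop}\label{prop:arrow}
Let
\[
p(x)=\det\begin{pmatrix}1+x_1&(x')^t\\x'&I_{d-1}\end{pmatrix}=1+x_1-|x'|^2 .
\]
For every $\alpha>0$ there is a unique probability measure satisfying~\eqref{eq:main}.
It is not log--concave if $\alpha<(d+1)/2$.
\end{prop}
\begin{proof}
We have
\[
p(x)^{-\alpha}=\frac1{\Gamma(\alpha)}\int_0^\infty s^{\alpha-1}e^{-s}\,e^{-sx_1}\,e^{s|x'|^2}\,ds,
\]
and $e^{s|x'|^2}$ is the Laplace transform of a centered Gaussian measure with covariance $2sI_{d-1}$.
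So the measure has a density on $\{y_1>0\}$ proportional to
\[
y_1^{\alpha-(d+1)/2}\exp\big(-y_1-|y'|^2/(4y_1)\big).
\]
This density is continuous there.
If $\alpha<(d+1)/2$, its restriction to the ray $y'=0$ is not log--concave.
\end{proof}

Taking $\alpha=N/2$ in Proposition~\ref{prop:arrow} shows that the conclusion of Theorem~\ref{thm:matrix}(iii) can fail whenever $N\le d$.

Let $\alpha_d$ be the infimum of the numbers $a>0$ such that every $\alpha\ge a$ has the property in Question~\ref{ques:main}.
Theorem~\ref{thm:main} and Proposition~\ref{prop:lorentz} give
\[
\frac{d-2}2\le\alpha_d\le1000d .
\]
Let $\beta_d$ be defined in the same way, using only determinants of Hermitian matrices.
By Gindikin's theorem~\cite{Gi}, applied to the space of all Hermitian $r\times r$ matrices with $r=\lfloor\sqrt d\rfloor$, every noninteger $\alpha<r-1$ fails.
So
\[
\lfloor\sqrt d\rfloor-1\le\beta_d\le1000d .
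\]

\begin{ques}\label{ques:open}
Is $\alpha_d=(d-2)/2$ for all $d\ge2$? Is $\beta_d=O(\sqrt d)$?
\end{ques}

The case $d=2$ of the first question is the BMV theorem.
By Proposition~\ref{prop:arrow}, a positive answer to the second cannot be obtained by proving log--concavity.

\begin{thebibliography}{99}

\bibitem{ASS} G.~Aarts, E.~Seiler and I.-O.~Stamatescu,
{\em Complex Langevin method: When can it be trusted?},
Phys. Rev. D {\bf81} (2010), 054508.

\bibitem{Ba} S.~Banach,
{\em \"Uber homogene Polynome in $(L^2)$},
Studia Math. {\bf7} (1938), 36--44.

\bibitem{BMV} D.~Bessis, P.~Moussa and M.~Villani,
{\em Monotonic converging variational approximations to the functional integrals in quantum statistical mechanics},
J. Math. Phys. {\bf16} (1975), 2318--2325.

\bibitem{Bo} C.~Borell,
{\em Convex measures on locally convex spaces},
Ark. Mat. {\bf12} (1974), 239--252.

\bibitem{CDT} B.~Collins, K.~J.~Dykema and F.~Torres--Ayala,
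{\em Sum--of--squares results for polynomials related to the Bessis--Moussa--Villani conjecture},
J. Stat. Phys. {\bf139} (2010), 779--799.

\bibitem{Ga} L.~G\aa rding,
{\em An inequality for hyperbolic polynomials},
J. Math. Mech. {\bf8} (1959), 957--965.

\bibitem{Gi} S.~G.~Gindikin,
{\em Invariant generalized functions in homogeneous domains},
Funct. Anal. Appl. {\bf9} (1975), 50--52.

\bibitem{He} O.~Hein\"avaara,
{\em Tracial joint spectral measures},
Invent. Math. {\bf239} (2025); arXiv:2310.03227.

\bibitem{HV} J.~W.~Helton and V.~Vinnikov,
{\em Linear matrix inequality representation of sets},
Comm. Pure Appl. Math. {\bf60} (2007), 654--674.

\bibitem{KS} I.~Klep and M.~Schweighofer,
{\em Sums of Hermitian squares and the BMV conjecture},
J. Stat. Phys. {\bf133} (2008), 739--760.

\bibitem{KMS} K.~Kozhasov, M.~Micha{\l}ek and B.~Sturmfels,
{\em Positivity certificates via integral representations},
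in Facets of Algebraic Geometry, Vol.~II, Cambridge Univ. Press, 2022.

\bibitem{LS} E.~H.~Lieb and R.~Seiringer,
{\em Equivalent forms of the Bessis--Moussa--Villani conjecture},
J. Stat. Phys. {\bf115} (2004), 185--190.

\bibitem{MSUZ} M.~Micha{\l}ek, B.~Sturmfels, C.~Uhler and P.~Zwiernik,
{\em Exponential varieties},
Proc. London Math. Soc. {\bf112} (2016), 27--56.

\bibitem{Pa} G.~Parisi,
{\em On complex probabilities},
Phys. Lett. B {\bf131} (1983), 393--395.

\bibitem{PRT} L.~P\u aunescu, F.~R\u adulescu and A.~Thom,
{\em The Bessis--Moussa--Villani conjecture in finite von Neumann algebras},
arXiv:2611.23122.

\bibitem{SS} A.~D.~Scott and A.~D.~Sokal,
{\em Complete monotonicity for inverse powers of some combinatorially defined polynomials},
Acta Math. {\bf213} (2014), 323--392.

\bibitem{St} H.~R.~Stahl,
{\em Proof of the BMV conjecture},
Acta Math. {\bf211} (2013), 255--290.

\bibitem{Ste} C.~Stein,
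{\em Approximate Computation of Expectations},
Institute of Mathematical Statistics, Hayward, CA, 1986.

\bibitem{W} D.~Wei,
preprint on Riesz kernels of hyperbolic polynomials, 2026 (cited from memory; details not verified).

\end{thebibliography}

\end{document}
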